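\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Reflection symmetry of embedded CMC surfaces]{Reflection symmetry of embedded constant mean curvature surfaces in the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an embedded constant mean curvature surface in the three-sphere has a reflection symmetry if it can be deformed, through such surfaces with non-negative mean curvature, to a symmetric doubling of a great sphere. The genus is arbitrary and no symmetry is assumed along the deformation. We deduce that the space of these surfaces is disconnected in every composite genus.
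\end{abstract}
\maketitle

\section{Introduction}

A central question about embedded surfaces of constant mean curvature (CMC) is how much symmetry they must have. Alexandrov \cite{Al} answered it for closed surfaces in $\RR^3$, in hyperbolic space and in a hemisphere, where reflection in moving planes shows that they are round. In the whole sphere $S^3$ the moving planes have no position from which to start, and there are examples of every genus \cite{La}.

For tori the answer is nevertheless known. Brendle \cite{Br} proved that an embedded minimal torus is congruent to the Clifford torus. Andrews and Li \cite{AL} proved the conjecture of Pinkall and Sterling \cite{PS} that every embedded CMC torus is rotational. Hauswirth, Kilian and Schmidt \cite{HKS} reached the same conclusion by deforming a given torus to a known one. In higher genus, the uniqueness theorems known to us take a group of symmetries as a hypothesis (see for example \cite{KW2,EP}).

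A closed surface of genus at least two has no continuous symmetry, so it is natural to look for a reflection. Let $\cM_g$ be the set of compact regions $\Omega\subset S^3\subset\RR^4$ whose boundary $\Sigma$ is a smooth connected embedded surface of genus $g$, with constant mean curvature $H\geq0$ for the outward normal $\nu$. The value of $H$ is not fixed, and $\cM_g$ carries the topology of smooth convergence. For $e\in S^3$, let $R_e$ be the reflection in the great sphere $E=S^3\cap e^\perp$. We call $\Omega$ a \emph{doubling} with mirror $E$ if
\begin{equation}\label{eq:doubling}
R_e(\Omega)=\Omega,\qquad\text{and}\qquad \nu(x)\cdot e\geq0\ \text{ whenever } x\in\Sigma,\ x\cdot e>0.
\end{equation}
Thus $\Omega$ lies between a graph over part of $E$ and the mirror image of that graph. We write $\cD_g\subset\cM_g$ for the set of doublings, with all possible mirrors.

The theorem of Andrews and Li implies that $\cD_1=\cM_1$. Examples of higher genus include the Lawson surfaces $\xi_{g,1}$ (see Proposition \ref{prop:examples}) and the symmetric minimal doublings of the equator constructed in \cite{Ka,KKMS}. We prove the following.

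\begin{theorem}\label{thm:main}
Let $g\geq2$.
\begin{enumerate}[label={(\roman*)}]
\item\label{it:open} The set $\cD_g$ is open and closed in $\cM_g$. In particular, every $\Omega\in\cM_g$ which can be joined to a doubling by a path in $\cM_g$ is invariant under reflection in a great sphere.
\item\label{it:balls} If $\Omega\in\cD_g$, then every maximal ball in $\Omega$ has its centre on the mirror, and the centres cover an open subset of it. The mirror is therefore unique, and every isometry preserving $\Omega$ preserves it.
\item\label{it:index} If $\Omega\in\cD_g$, then on functions which are odd under the reflection the Jacobi operator of $\Sigma$ has index one and nullity three. The odd Jacobi fields are those induced by rotations which tilt the mirror.
\item\label{it:area} If $\Omega\in\cD_g$, then the area of $\Sigma$ is at most $24\pi$, whatever the values of $g$ and $H$.
\item\label{it:disconnected} If $g=mk$ with $m,k\geq2$, then neither side of the Lawson surface $\xi_{m,k}$ lies in a component of $\cM_g$ containing a doubling. In particular $\cM_g$ is disconnected for every composite $g$.
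\end{enumerate}
\end{theorem}

The main assertion is \ref{it:open}, and it rests on \ref{it:index}. The closest earlier result we know is that of Kapouleas and Wiygul \cite{KW1}, who computed the whole index and nullity of $\xi_{g,1}$ using its full symmetry group. Here one reflection is enough, for any doubling and any $H\geq0$, and the surface may be degenerate in the even directions. The theorem falls short of a classification in higher genus. It gives no symmetry on components of $\cM_g$ which contain no doubling, and it does not decide whether $\xi_{2,1}$ is the only embedded minimal surface of genus two.

The proof begins with the touching balls used by Andrews \cite{An}, Brendle \cite{Br} and Andrews--Li \cite{AL}. On a torus their curvature is compared with the trace-free second fundamental form, and this comparison breaks down at the umbilic points present in higher genus. In Section \ref{sec:balls} we use the tangent balls centred on the mirror. Their curvature satisfies an exact identity, in which umbilic points do no harm. It shows that the orthogonal projection of $\Sigma$ along $e$ is a convex surface in $\RR^3$.

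The Gauss map of that convex surface sends a point of $\Sigma$ to the centre of its ball. It carries the odd part of the second variation to a quadratic form on $S^2$ which annihilates the linear functions. In Section \ref{sec:form} we show that such a form has at most one negative direction. This is a version of Minkowski's quadratic inequality for mixed volumes (see \cite{BF,SvH}, and \cite{Iz} for a discrete analogue). We prove it by Hilbert's continuity method together with the nodal argument of Cheng \cite{Ch}. Sections \ref{sec:jacobi} and \ref{sec:persistence} apply it to the Jacobi operator and complete the proof.

\section{Interior balls centred on the mirror}\label{sec:balls}

Throughout this section $\Omega\in\cD_g$, $g\geq2$, and $e$ is as in \eqref{eq:doubling}. We write $A=d\nu$ for the shape operator, so that small balls have positive curvature. Its eigenvalues are $H\pm\mu$ with $\mu\geq0$, and $\mathring A=A-H$ is its trace-free part. The Gauss curvature is $K=1+H^2-\mu^2$.

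The Hopf differential is holomorphic \cite{Ho}. Since $g\geq2$, it is not identically zero and it does vanish somewhere. So the zero set of $\mu$ is finite and non-empty, and away from it
\begin{equation}\label{eq:simons}
\Delta\log\mu=2K.
\end{equation}

Put $w=x\cdot e$ and $v=\nu\cdot e$. The Gauss and Codazzi equations give
\begin{equation}\label{eq:basic}
\nabla v=A\nabla w,\qquad \Delta w=-2w-2Hv,\qquad \Delta v=-2Hw-|A|^2v.
\end{equation}
Since $R_e$ preserves $\Omega$, both functions are odd. Hence $v=0$ on $\Sigma\cap E$, and there $\nabla w=e$. It follows that
$$
s=\frac vw
$$
extends to a smooth even function on $\Sigma$. Along $\Sigma\cap E$ we have $Ae=\nabla v=se$, so $s$ is a principal curvature there.

Let $\Sigma_+=\Sigma\cap\{w\geq0\}$. This is the quotient of $\Sigma$ by $R_e$, so it is a compact connected surface with non-empty boundary $\Sigma\cap E$. We denote its interior by $\Sigma_+^\circ$.

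\begin{lemma}\label{lem:sigma}
The function $\sigma=s-H$ is positive on $\Sigma$.
\end{lemma}

\begin{proof}
Let $\varphi=v-Hw=\sigma w$. From \eqref{eq:basic} and $|A|^2=2H^2+2\mu^2$ we find
\begin{equation}\label{eq:phi}
\nabla\varphi=\mathring A\nabla w,\qquad \Delta\varphi=-2\mu^2v.
\end{equation}
So $\varphi$ is superharmonic on $\Sigma_+$ and vanishes on the boundary. It is not identically zero, since $|\nabla\varphi|=\mu$ on the boundary. By the strong maximum principle and Hopf's lemma, $\varphi$ is positive inside and has positive inward derivative on the boundary.
\end{proof}

The following identity drives the rest of the paper.

\begin{proposition}\label{prop:identity}
Let $\alpha=\mu/\sigma$. At every point of $\Sigma_+^\circ$ where $\mu>0$,
\begin{equation}\label{eq:identity}
\Delta\log\alpha=(\alpha^2-1)\left(2H\sigma+\frac{|\nabla w|^2}{w^2}\right).
\end{equation}
\end{proposition}

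\begin{proof}
Write $\eta=\nabla w/w$. Substituting $\varphi=\sigma w$ in \eqref{eq:phi} and using \eqref{eq:basic}, we obtain
$$
\nabla\log\sigma+\eta=\frac{\mathring A\eta}{\sigma},\qquad
\Delta\sigma+2\eta\cdot\nabla\sigma=(2+2Hs)\sigma-2\mu^2s.
$$
Since $\mathring A^2=\mu^2I$, the first equation gives $|\nabla\log\sigma+\eta|^2=\alpha^2|\eta|^2$. The second, with $s=H+\sigma$, then gives
\begin{align*}
\Delta\log\sigma
&=2+2Hs-\frac{2\mu^2s}{\sigma}+|\eta|^2-|\nabla\log\sigma+\eta|^2\\
&=2(1+H^2-\mu^2)+(1-\alpha^2)\left(2H\sigma+|\eta|^2\right).
\end{align*}
Subtracting this from \eqref{eq:simons} proves \eqref{eq:identity}.
\end{proof}

\begin{corollary}\label{cor:pinch}
We have $s>H+\mu$ on $\Sigma_+^\circ$, and $s=H+\mu$ on $\partial\Sigma_+$.
\end{corollary}

\begin{proof}
On the boundary $s$ is a principal curvature larger than $H$, so $\alpha=1$. Because $H\geq0$, the function $\log\alpha$ is subharmonic on the open set $\{\alpha>1\}\subset\Sigma_+^\circ$. It vanishes on the boundary of this set, which must therefore be empty.

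Suppose $\alpha=1$ at an interior point. Near that point \eqref{eq:identity} has the form $\Delta\log\alpha=c\log\alpha$, with $c\geq0$ bounded and $\log\alpha\leq0$. The strong maximum principle gives $\alpha=1$ nearby, and by connectedness $\alpha\equiv1$. Then $\mu=\sigma$ has no zeros, which is impossible for $g\geq2$.
\end{proof}

Now define
\begin{equation}\label{eq:centre}
p=sx-\nu,\qquad \xi=\frac{p}{|p|}=\frac{sx-\nu}{\sqrt{1+s^2}}.
\end{equation}
Since $p\cdot e=0$, this gives a smooth even map $\xi:\Sigma\to E$. The set
$$
B_x=\{y\in S^3:\ p(x)\cdot y\geq s(x)\}
$$
is the geodesic ball with centre $\xi(x)$ and boundary curvature $s(x)$ which is tangent to $\Sigma$ at $x$ from the inside.

Let $\pi:\RR^4\to e^\perp$ be the orthogonal projection. It maps the open hemisphere $S^3_+=\{y\cdot e>0\}$ diffeomorphically onto the open unit ball $\mathbb B\subset e^\perp$.

\begin{theorem}\label{thm:convex}
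The set $U=\pi(S^3_+\setminus\Omega)$ is convex. For every $x\in\Sigma$ the ball $B_x$ lies in $\Omega$, and if $x\notin E$ it meets $\Sigma$ only at $x$ and $R_ex$. The map $\xi$ is a diffeomorphism from $\Sigma_+^\circ$ onto an open subset of $E$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:sigma}, $v>0$ on $\Sigma_+^\circ$. In particular $e\notin\Sigma$, and a meridian running from $E$ to $e$ leaves $\Omega$ whenever it meets $\Sigma_+^\circ$. So $U$ is star-shaped about the origin, and hence connected.

The boundary of $U$ in $\mathbb B$ is the smooth surface $\pi(\Sigma_+^\circ)$. For a tangent vector $X$ of $\Sigma$ we have
$$
p\cdot\pi X=0,\qquad p\cdot\pi(-\nu)=1,\qquad dp(X)\cdot\pi X=s|X|^2-AX\cdot X.
$$
The first two equations show that $\xi$ is the outward unit normal of $U$. The third, with Corollary \ref{cor:pinch}, shows that the second fundamental form of $\pi(\Sigma_+^\circ)$ is positive definite. Thus $\xi$ is a local diffeomorphism on $\Sigma_+^\circ$. Moreover, near each $z\in\pi(\Sigma_+^\circ)$ the set $\overline U\setminus\{z\}$ lies strictly on one side of the tangent plane at $z$.

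Convexity follows by the classical argument of Tietze. The pairs of points of $U$ joined by a segment in $U$ form a non-empty open subset of $U\times U$. This subset is also closed. Indeed a limiting segment lies in $\overline U\cap\mathbb B$, and by the preceding paragraph it cannot pass through a point of $\pi(\Sigma_+^\circ)$. Since $U$ is connected, it is convex.

Fix $x\in\Sigma_+^\circ$. The tangent plane $\{z:\ p(x)\cdot z=s(x)\}$ supports $\overline U$ at $\pi x$. It contains no other point of $\overline U$, since otherwise it would contain a segment of $\overline U$ ending at $\pi x$. As $\pi(\Sigma)\subset\overline U$, we conclude that for all $y\in\Sigma$
\begin{equation}\label{eq:Z}
s(x)(1-x\cdot y)+\nu(x)\cdot y=s(x)-p(x)\cdot\pi y\geq0,
\end{equation}
with equality only for $y=x$ and $y=R_ex$. The left side is the two-point function of \cite{An,Br,AL}. So the interior of $B_x$ misses $\Sigma$, and $B_x\subset\Omega$. Symmetry and continuity extend this inclusion to all $x\in\Sigma$.

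Finally, suppose $x,y\in\Sigma_+^\circ$ and $\xi(x)=\xi(y)$. Then $\pi x$ and $\pi y$ lie in the same supporting plane, so $x=y$.
\end{proof}

\begin{corollary}\label{cor:maximal}
The maximal balls in $\Omega$ are exactly the balls $B_x$, $x\in\Sigma$.
\end{corollary}

\begin{proof}
A strictly larger ball tangent at $x$ cannot lie in $\Omega$. If $x\notin E$ it would contain $R_ex\in\Sigma$ in its interior. If $x\in E$ its boundary curvature would be less than the principal curvature $s(x)$. So each $B_x$ is maximal. Conversely, a maximal ball touches $\Sigma$ at some point $x$, and balls tangent at $x$ from the inside are nested, so it equals $B_x$.
\end{proof}

\begin{corollary}\label{cor:area}
The area of $\Sigma$ is at most $24\pi$.
\end{corollary}

\begin{proof}
We have $|\nabla w|^2+w^2+v^2=1$. The Jacobian of $\pi$ on $\Sigma_+$ is therefore $\rho=w\sqrt{1+s^2}\leq1$. A convex surface inside the unit ball has area at most $4\pi$, so $\int_{\Sigma_+}\rho\leq4\pi$. By \eqref{eq:basic}, $\int_{\Sigma_+}|\nabla w|^2=\int_{\Sigma_+}(2+2Hs)w^2$. Using $0\leq H<s$, we get
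$$
|\Sigma_+|=\int_{\Sigma_+}(3+2Hs+s^2)w^2\leq3\int_{\Sigma_+}\rho^2\leq12\pi.\qedhere
$$
\end{proof}

\section{A quadratic form on the two-sphere}\label{sec:form}

We first record the nodal argument of Cheng \cite{Ch} in the form we need.

\begin{lemma}\label{lem:nodal}
Let $D$ be a connected surface, possibly with boundary, which is homeomorphic to a subset of $S^2$. Let $u\not\equiv0$ be continuous on $D$, and suppose that in the interior it solves a homogeneous linear second order elliptic equation with smooth coefficients. If $\{u>0\}$ and $\{u<0\}$ are both connected, then $u$ and $du$ do not vanish together at any interior point. Consequently, a linear space of such solutions has dimension at most three.
\end{lemma}

\begin{proof}
Suppose $u$ and $du$ vanish at $x_0$. By unique continuation and the theorem of Bers \cite{Be}, in suitable coordinates the leading term of $u$ at $x_0$ is a non-zero harmonic polynomial of degree at least two. So there are four short segments issuing from $x_0$ on which, in cyclic order, $u$ has alternating signs. Join the ends of the two positive segments within $\{u>0\}$, and the ends of the two negative ones within $\{u<0\}$. We obtain two closed curves which meet only at $x_0$ and cross there. This cannot happen in $S^2$. The last assertion follows because vanishing of $u$ and $du$ at $x_0$ imposes three linear conditions.
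\end{proof}

By Courant's nodal domain theorem, Lemma \ref{lem:nodal} applies to the second eigenspace of a self-adjoint elliptic operator on $S^2$. It applies equally to the second Dirichlet eigenspace on a compact surface of genus zero with boundary.

\begin{proposition}\label{prop:form}
Let $\Sigma$ be a closed Riemannian surface, and let $\xi:\Sigma\to S^2$ and $\rho:\Sigma\to\RR$ be smooth, with $\rho\,d\xi\not\equiv0$. For $f\in C^\infty(S^2)$ define
\begin{equation}\label{eq:q}
q(f)=\int_\Sigma\rho^2\left(|\nabla(f\circ\xi)|^2-|d\xi|^2(f\circ\xi)^2\right).
\end{equation}
Suppose that the associated bilinear form satisfies $q(\ell,f)=0$ for every linear function $\ell$ and every $f$. Then $q$ is not negative definite on any two-dimensional subspace of $C^\infty(S^2)$.
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth, strictly positive probability density on $SO(3)$, and put
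$$
q_\chi(f)=\int_{SO(3)}\chi(\gamma)\,q(f\circ\gamma)\,d\gamma.
$$
Rotations preserve the space of linear functions, so $q_\chi(\ell,f)=0$ as well. As $\chi$ concentrates at the identity, $q_\chi$ converges to $q$ on each finite-dimensional subspace. It is therefore enough to prove the assertion for $q_\chi$.

The form $q$ is the integral of $df_y(Y)^2-f(y)^2$ against a finite non-zero positive measure on the unit tangent bundle $\{(y,Y)\}$ of $S^2$. The group $SO(3)$ acts simply transitively on this bundle. Averaging with $\chi$ is thus a convolution, and it replaces the measure by a smooth positive density. Integrating over the fibres, we find
$$
q_\chi(f)=\int_{S^2}\left(T(df,df)-(\tr T)f^2\right),
$$
where $T$ is a smooth positive definite symmetric tensor.

For $0\leq t\leq1$ consider the form
$$
q_t(f)=(1-t)\int_{S^2}\left(|df|^2-2f^2\right)+t\,q_\chi(f).
$$
It defines a self-adjoint elliptic operator on $S^2$, whose eigenvalues
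$$
\lambda_1(t)<\lambda_2(t)\leq\lambda_3(t)\leq\cdots
$$
depend continuously on $t$. The kernel always contains the three-dimensional space of linear functions. Since $\lambda_1(t)$ is simple, it is negative.

The set of $t$ with $\lambda_2(t)=0$ is closed and contains $t=0$. If $\lambda_2(t_0)=0$, then this eigenvalue has multiplicity exactly three by Lemma \ref{lem:nodal}, so $\lambda_5(t_0)>0$. For $t$ near $t_0$ we then have $\lambda_1(t)<0<\lambda_5(t)$, and the three zero eigenvalues must be $\lambda_2(t)$, $\lambda_3(t)$ and $\lambda_4(t)$. The set is therefore also open. Hence $\lambda_2(1)=0$, and $q_\chi$ has index one.
\end{proof}

Lemma \ref{lem:nodal} also gives a convenient way to recognize minimal doublings. The argument is adapted from Brendle's proof that embedded self-shrinkers of genus zero are star-shaped \cite{Br2}.

\begin{proposition}\label{prop:examples}
Let $\Sigma\subset S^3$ be a closed embedded minimal surface of genus $g\geq1$. Suppose that it is invariant under $R_e$, and that $\Sigma_+$ has genus zero. Then one side of $\Sigma$ is a doubling. In particular this holds for $\xi_{g,1}$.
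\end{proposition}

\begin{proof}
At a point of $\Sigma\cap E$ the normal line is invariant under $R_e$. If it were spanned by $e$, then $\Sigma$ would agree with $E$ near that point, hence everywhere. So $\nu$ is fixed there, and $R_e$ preserves each side of $\Sigma$.

Suppose that $\nu(x_0)\cdot e=0$ for some $x_0\in\Sigma_+^\circ$. The function $u(y)=\nu(x_0)\cdot y$ is even, solves $\Delta u+2u=0$, and vanishes with its differential at $x_0$. By the two-piece theorem of Ros \cite{Ro}, each open hemisphere meets $\Sigma$ in a connected set. So $\{u>0\}$ and $\{u<0\}$ are connected in $\Sigma$, and hence in its quotient $\Sigma_+$. This contradicts Lemma \ref{lem:nodal}. Thus $\nu\cdot e$ has one sign on $\Sigma_+^\circ$, and one of the two sides satisfies \eqref{eq:doubling}.

The surface $\xi_{g,1}$ has a mirror which meets it in $g+1$ closed curves. Each half has Euler characteristic $1-g$, and so has genus zero.
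\end{proof}

\section{Odd Jacobi fields}\label{sec:jacobi}

We return to a doubling $\Omega\in\cD_g$ with $g\geq2$. The Jacobi operator and the index form of $\Sigma$ are
$$
J=\Delta+|A|^2+2,\qquad I(u)=-\int_\Sigma uJu.
$$
Odd functions on $\Sigma$ correspond to functions on $\Sigma_+$ with Dirichlet boundary conditions. For $a\in e^\perp$, the Killing field
$$
K_a(x)=(a\cdot x)e-(e\cdot x)a
$$
tilts the mirror. Its normal component is the odd Jacobi field
\begin{equation}\label{eq:tilt}
j_a=(a\cdot x)v-w(a\cdot\nu)=\rho\,a\cdot\xi,\qquad \rho=w\sqrt{1+s^2}.
\end{equation}
So these fields are, up to a common factor, the coordinates of the centre map \eqref{eq:centre}. They form a three-dimensional space, because the image of $\xi$ contains an open subset of $E$.

\begin{theorem}\label{thm:index}
On odd functions, $J$ has index one and kernel $\{j_a:\ a\in e^\perp\}$.
\end{theorem}

\begin{proof}
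By \eqref{eq:tilt} we have $J(\rho\xi)=0$. Taking the inner product with $\xi$ and using $|\xi|=1$ gives $J\rho=\rho|d\xi|^2$. For any smooth function $h$ on $\Sigma$, integration by parts gives
$$
I(\rho h)=\int_\Sigma\left(\rho^2|\nabla h|^2-h^2\rho J\rho\right).
$$
Identifying $E$ with $S^2$, we see that $I(\rho\,f\circ\xi)$ is the form $q(f)$ of \eqref{eq:q}. When $f$ is linear, $\rho\,f\circ\xi$ is a Jacobi field. So Proposition \ref{prop:form} applies.

Suppose that $I$ is negative definite on a two-dimensional space of odd functions. Odd functions vanishing near $\Sigma\cap E$ are dense among the odd functions in $H^1(\Sigma)$, so we may take the space to consist of smooth functions of this kind. By Theorem \ref{thm:convex}, $\xi$ is a diffeomorphism from $\Sigma_+^\circ$ onto its image, and $\rho>0$ on $\Sigma_+^\circ$. Each function in the space therefore equals $\rho\,f\circ\xi$ for a unique smooth $f$ with compact support in $\xi(\Sigma_+^\circ)$. This contradicts Proposition \ref{prop:form}, so the odd index is at most one.

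The first Dirichlet eigenvalue of $-J$ on $\Sigma_+$ is simple, while zero has multiplicity at least three. Hence the first eigenvalue is negative and the second is zero. Theorem \ref{thm:convex} shows that $\Sigma_+^\circ$ is homeomorphic to a subset of $S^2$. By Courant's theorem and Lemma \ref{lem:nodal}, the second eigenvalue has multiplicity at most three.
\end{proof}

\section{Persistence of the symmetry}\label{sec:persistence}

We now deduce that the reflection symmetry of a doubling cannot be lost under perturbation.

\begin{proposition}\label{prop:open}
Let $g\geq2$ and $\Omega\in\cD_g$. If $\Omega_i\to\Omega$ in $\cM_g$, then $\Omega_i\in\cD_g$ for all large $i$.
\end{proposition}

\begin{proof}
Write surfaces close to $\Sigma$ as normal graphs over $\Sigma$. The graph function of $\exp(K_a)\Sigma$ has derivative $a\mapsto j_a$ at $a=0$, and this linear map is injective. By the implicit function theorem there are $a_i\to0$ such that $\exp(K_{a_i})\partial\Omega_i$ is the graph of a function $u_i$ which is $L^2$-orthogonal to every $j_a$. We replace $\Omega_i$ by its rotated copy. Then $u_i\to0$ smoothly.

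Let $\mathcal H(u)$ be the mean curvature of the graph of $u$. Since $R_e$ preserves $\Omega$, we have $\mathcal H(u\circ R_e)=\mathcal H(u)\circ R_e$. The function $\mathcal H(u_i)$ is constant, so $\mathcal H(u_i\circ R_e)=\mathcal H(u_i)$. Therefore the odd function $z_i=u_i-u_i\circ R_e$ satisfies
$$
L_iz_i=0,\qquad L_i=-2\int_0^1D\mathcal H\big(tu_i+(1-t)u_i\circ R_e\big)\,dt.
$$
The coefficients of $L_i$ converge uniformly to those of $J$. Also $z_i$ is orthogonal to every $j_a$, because $u_i$ is and the $j_a$ are odd. Theorem \ref{thm:index} and the elliptic estimate give a constant $C$ independent of $i$ with
$$
\|z_i\|_{H^2}\leq C\|Jz_i\|_{L^2}=C\|(J-L_i)z_i\|_{L^2}\leq o(1)\,\|z_i\|_{H^2}.
$$
So $z_i=0$ for large $i$, which means that $R_e(\Omega_i)=\Omega_i$.

On $\partial\Omega_i$ the functions $\nu\cdot e$ and $x\cdot e$ are now odd. Pulled back to $\Sigma$, they converge smoothly to $v$ and $w$. Since $dw\neq0$ on $\Sigma\cap E$, their quotient converges uniformly to $s$. By Lemma \ref{lem:sigma} it is positive for large $i$, and \eqref{eq:doubling} holds for $\Omega_i$.
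\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that doublings $\Omega_i$ with mirrors $e_i^\perp$ converge to $\Omega$ in $\cM_g$. A subsequence of the $e_i$ converges, and both conditions in \eqref{eq:doubling} pass to the limit. So $\cD_g$ is closed. It is open by Proposition \ref{prop:open}, and this proves \ref{it:open}.

By Corollary \ref{cor:maximal} the centres of the maximal balls form the set $\xi(\Sigma)\subset E$, which contains an open subset of $E$ by Theorem \ref{thm:convex}. This set depends only on $\Omega$, and it lies in just one great sphere. This proves \ref{it:balls}. Items \ref{it:index} and \ref{it:area} are Theorem \ref{thm:index} and Corollary \ref{cor:area}.

For \ref{it:disconnected}, recall from \cite{La} that $\xi_{m,k}$ has genus $mk$. It is invariant under rotation through $2\pi/(m+1)$ in a plane $\Pi\subset\RR^4$, and under rotation through $2\pi/(k+1)$ in $\Pi^\perp$. Each of these rotations has order at least three, and each preserves the two sides of the surface. Indeed, if one exchanged the sides, its circle of fixed points would lie in the surface. It would then preserve the tangent planes along that circle, and so have order at most two.

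A line in $\RR^4$ preserved by the first rotation lies in $\Pi^\perp$, and a line preserved by the second lies in $\Pi$. So no great sphere is preserved by both. By \ref{it:balls} neither side of $\xi_{m,k}$ is a doubling, and by \ref{it:open} neither lies in a component containing one. Since $\cD_g$ is non-empty by Proposition \ref{prop:examples}, the space $\cM_g$ is disconnected.
\end{proof}

\begin{thebibliography}{KKMS}

\bibitem[Al]{Al} A. D. Alexandrov, \emph{A characteristic property of spheres}, Ann. Mat. Pura Appl. \textbf{58} (1962), 303--315.

\bibitem[An]{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem[AL]{AL} B. Andrews and H. Li, \emph{Embedded constant mean curvature tori in the three-sphere}, J. Differential Geom. \textbf{99} (2015), 169--189.

\bibitem[Be]{Be} L. Bers, \emph{Local behavior of solutions of general linear elliptic equations}, Comm. Pure Appl. Math. \textbf{8} (1955), 473--496.

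\bibitem[BF]{BF} T. Bonnesen and W. Fenchel, \emph{Theorie der konvexen K\"orper}, Springer, Berlin, 1934.

\bibitem[Br1]{Br} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. \textbf{211} (2013), 177--190.

\bibitem[Br2]{Br2} S. Brendle, \emph{Embedded self-similar shrinkers of genus $0$}, Ann. of Math. \textbf{183} (2016), 715--728.

\bibitem[Ch]{Ch} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. \textbf{51} (1976), 43--55.

\bibitem[EP]{EP} J. M. Espinar and J. P\'erez, \emph{Genus two embedded minimal surfaces in $\mathbb S^3$ with dihedral symmetry}, arXiv:2511.16295.

\bibitem[HKS]{HKS} L. Hauswirth, M. Kilian and M. U. Schmidt, \emph{Mean-convex Alexandrov embedded constant mean curvature tori in the 3-sphere}, Proc. Lond. Math. Soc. \textbf{112} (2016), 588--622.

\bibitem[Ho]{Ho} H. Hopf, \emph{Differential geometry in the large}, Lecture Notes in Math. \textbf{1000}, Springer, Berlin, 1983.

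\bibitem[Iz]{Iz} I. Izmestiev, \emph{The Colin de Verdi\`ere number and graphs of polytopes}, Israel J. Math. \textbf{178} (2010), 427--444.

\bibitem[Ka]{Ka} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017), 393--449.

\bibitem[KW1]{KW1} N. Kapouleas and D. Wiygul, \emph{The index and nullity of the Lawson surfaces $\xi_{g,1}$}, Camb. J. Math. \textbf{8} (2020), 363--405.

\bibitem[KW2]{KW2} N. Kapouleas and D. Wiygul, \emph{The Lawson surfaces are determined by their symmetries and topology}, arXiv:2010.09371.

\bibitem[KKMS]{KKMS} M. Karpukhin, R. Kusner, P. McGrath and D. Stern, \emph{Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization}, arXiv:2402.13121.

\bibitem[La]{La} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970), 335--374.

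\bibitem[PS]{PS} U. Pinkall and I. Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. \textbf{130} (1989), 407--451.

\bibitem[Ro]{Ro} A. Ros, \emph{A two-piece property for compact minimal surfaces in a three-sphere}, Indiana Univ. Math. J. \textbf{44} (1995), 841--849.

\bibitem[SvH]{SvH} Y. Shenfeld and R. van Handel, \emph{The extremals of Minkowski's quadratic inequality}, Duke Math. J. \textbf{171} (2022), 957--1027.

\end{thebibliography}

\end{document}
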